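\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Laps}{(-\Delta)^s}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title{An extension approach to stable solutions of fractional semilinear equations: critical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularity of stable solutions to $\Laps u=f(u)$, $0<s<1$, for general nonlinearities. We replace the equation by a local degenerate problem in one more dimension and work in weighted Sobolev spaces. If $f$ is nonnegative and nondecreasing and $s\ge 2/5$, we prove a universal interior H\"older estimate in dimensions $n<2s+8\sqrt{(6s-1)/5}$. If $f$ is convex and $s<1/2$, we prove such an estimate for $n\le4$. It follows that the extremal solution in a convex domain is bounded for $n\le4$, all $s$ and all convex $f$. Without convexity of $f$, it is bounded for $n\le6$ if $s\ge1/2$, and in the optimal range $n\le9$ if $s\ge0.86$. In a ball we determine the critical dimension for every $s$. An explicit singular solution shows that this dimension cannot be improved.
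\end{abstract}

\section{Introduction}\label{sec:intro}
Stable solutions of reaction--diffusion equations describe equilibria that persist under small perturbations, for instance in models of combustion. Whether they can be singular depends on the dimension. For classical diffusion this question was raised by Brezis and V\'azquez \cite{Br,BV}. It was answered by Cabr\'e and Capella \cite{CC} in the radial case, and by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} in general: singularities first occur in dimension ten. This work concerns the same question for fractional diffusion.

Let $\Omega\subset\R^n$ be a bounded smooth domain, $s\in(0,1)$ and $\lambda>0$. We consider
\begin{equation}\label{gelfand}
\Laps u=\lambda f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^n\setminus\Omega,
\end{equation}
where
\begin{equation}\label{hypf}
f\in C^1([0,\infty))\cap C^2((0,\infty)),\quad f'\ge0,\quad f(0)>0,\quad \lim_{t\to\infty}f(t)/t=\infty .
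\end{equation}
This problem has a branch of bounded stable solutions $u_\lambda$, $0<\lambda<\lambda^*$, which increases to the \emph{extremal solution} $u^*$. The open problem, which goes back to \cite{CDDS,RS}, is to find the pairs $(n,s)$ for which $u^*$ is bounded whatever the nonlinearity. The natural candidate is the range
\begin{equation}\label{gamma}
\frac{\Gamma(\frac n2)\,\Gamma(1+s)}{\Gamma(\frac{n-2s}2)}>\frac{\Gamma^2(\frac{n+2s}4)}{\Gamma^2(\frac{n-2s}4)},
\end{equation}
in which the logarithmic solution of the exponential equation in $\R^n$ is unstable. For $2s<n\le7$ this condition holds for all $s$. It holds for $s>0.282\ldots$ if $n=8$, for $s>0.632\ldots$ if $n=9$, and never if $n\ge10$; see \cite{R}.

The main difficulty is nonlocality. We handle it with the local reformulation that Nochetto, Ot\'arola and Salgado \cite{NOS} used for the numerical analysis of the linear problem. The extension of Caffarelli and Silvestre \cite{CS} turns $\Laps u=f(u)$ into
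\begin{equation}\label{ext}
\operatorname{div}(y^\alpha\nabla U)=0\ \text{ for }y>0,\qquad
-\lim_{y\downarrow0}y^\alpha\partial_yU=d_sf(u),\qquad u=U(\cdot,0),
\end{equation}
with $\alpha=1-2s$ and $d_s=2^{1-2s}\Gamma(1-s)/\Gamma(s)$. As in \cite{NOS}, we work with the Muckenhoupt weight $y^\alpha$. We separate variables on an unbounded domain and estimate the error of truncating to a bounded one. We also treat tangential derivatives differently from derivatives in the extended variable $y$. Since \eqref{ext} is local, our interior estimates apply to both the integral and the spectral fractional Laplacian.

To describe the results, set
\begin{equation}\label{ns}
n_s=2s+8\sqrt{(6s-1)/5},\qquad \tfrac25\le s<1 .
\end{equation}
The condition $n<n_s$ includes the following cases.
\[
\begin{array}{c|ccccc}
s\ge & 0.40&0.50&0.61&0.73&0.86\\ \hline
n\le & 5&6&7&8&9
\end{array}
\]
\begin{enumerate}
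\item Stable solutions satisfy an interior H\"older estimate that is independent of $f$ in two situations: $f,f'\ge0$ and $n<n_s$ (Theorem~\ref{T:monotone}); and $f$ convex, $s<1/2$ and $n\le4$ (Theorem~\ref{T:convex}).
\item In both situations $u^*$ is bounded if $\Omega$ is convex (Theorem~\ref{T:domains}). For $s\ge0.86$ this solves the problem in convex domains, the answer being $n\le9$.
\item In a ball, \eqref{gamma} is the exact answer for every $s$ (Theorem~\ref{T:ball}).
\end{enumerate}
We do not reach the full range \eqref{gamma} in general convex domains when $s<0.86$; see Remark~\ref{R:open}.

Let us compare these results with the literature. Ros-Oton and Serra \cite{RS} proved that $u^*$ is bounded for $n<4s$ if $f$ is convex, and for $n<10s$ if $ff''/(f')^2$ has a limit at infinity. Note that $n_s>10s$. Ros-Oton \cite{R} reached \eqref{gamma} for $f(u)=e^u$ in domains that are symmetric and convex in each coordinate direction; see also \cite{HY} for this nonlinearity. The closest work is that of Cabr\'e and Sanz-Perela \cite{CSP}. They adapted \cite{CFRS} to $s=1/2$ and obtained a universal H\"older estimate for $n\le4$ and nonnegative convex $f$. We are not aware of such an estimate for other values of $s$, and for extremal solutions with $s=1/2$ we gain two dimensions.

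In a ball, boundedness for general $f$ is known if $2\le n<2(s+2+\sqrt{2s+2})$. This is due to Capella, D\'avila, Dupaigne and Sire \cite{CDDS} for the spectral operator, and to Sanz-Perela \cite{SP} for the integral one. In each of the dimensions $7$, $8$ and $9$ it leaves an interval of values of $s$ that satisfy \eqref{gamma}. We close these three gaps and prove the converse.

We start from the test function of \cite{CC,CFRS,CSP}, a weighted radial derivative, whose natural limit in \eqref{ext} is $n<10s$. Our gain comes from adding a free corrector to it. When $f'\ge0$, the resulting inequality still does not contain $f$, and we can minimize over the corrector exactly. For small $s$ we add a corrector to second tangential derivatives instead.

The paper is organized as follows. In \S\ref{sec:prelim} we fix the functional setting. In \S\ref{sec:symbol} we prove two inequalities for quotients of Gamma functions. We use them in \S\ref{sec:monotone}, which deals with nondecreasing nonlinearities. Convex nonlinearities are treated in \S\ref{sec:convex}, and extremal solutions in \S\ref{sec:extremal}.

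\section{Notation and preliminaries}\label{sec:prelim}
Points of $\R^n\times[0,\infty)$ are denoted by $X=(x,y)$. We write $B_r(z)$ for a ball in $\R^n$ and $B_r^+=\{|X|<r,\ y\ge0\}$. We set
\[
m=\frac{n-2s}2,\qquad \diff\mu=d_s^{-1}y^\alpha\diff X,\qquad \Lc=y^{-\alpha}\operatorname{div}(y^\alpha\nabla\,\cdot\,).
\]
Then $\mu(B_r^+)=Cr^{2m+2}$ and $\Lc|X|^{-\gamma}=\gamma(\gamma-2m)|X|^{-\gamma-2}$. Function spaces on subsets of the half-space always refer to $\mu$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. Integrals with respect to $\diff x$ involve traces on $\{y=0\}$, unless a height is specified. A function is \emph{spherical} if it depends only on $|X|$, and \emph{radial} if it depends only on $(|x|,y)$. By $a\lesssim b$ we mean $a\le Cb$, where $C$ depends only on $n$ and $s$. In particular, $C$ never depends on $f$. In view of Remark~\ref{R:dummy} below, we assume $n\ge2$.

\subsection{Weighted spaces and potentials}
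Let $\V$ be the completion of $C_c^\infty(\R^n\times[0,\infty))$ in the norm $\|\nabla\cdot\|$. Integration along rays gives Hardy's inequality
\begin{equation}\label{hardy}
m\,\big\|\psi/|X|\big\|\le\|\nabla\psi\|\qquad\forall\psi\in\V .
\end{equation}
For $\varphi\in L^{2n/(n+2s)}(\R^n)$, let $P\varphi\in\V$ solve $\int\nabla P\varphi\cdot\nabla\xi\diff\mu=\int\varphi\,\xi\diff x$ for all $\xi\in\V$. By \cite{CS},
\[
P\varphi(X)=c_{n,s}\int_{\R^n}|X-(z,0)|^{-2m}\varphi(z)\diff z,
\]
and the trace of $P\varphi$ is the Riesz potential $I\varphi=(-\Delta)^{-s}\varphi$. We write
\[
\|\varphi\|_*^2=\int\varphi\,I\varphi\diff x=\|\nabla P\varphi\|^2 .
\]

We shall use four standard facts.
\begin{enumerate}
\item[(i)] The Poincar\'e inequality holds on the unit half-sphere with the $A_2$ weight $y^\alpha$ \cite{FKS}.
\item[(ii)] A weak solution $h$ of \eqref{ext} in $B_R^+$ with $f=0$ is smooth up to $y=0$ and even in $y$. Moreover, $\sup_{B_r^+}|\nabla h|\le C(r,R)\|\nabla h\|_{L^2(B_R^+)}$ for $r<R$ \cite{STV}.
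\item[(iii)] Away from $y=0$, solutions of $\operatorname{div}(y^{\pm\alpha}\nabla w)=0$ satisfy the usual scale invariant interior estimates.
\item[(iv)] If $M\ge0$ is bounded and $M(\rho)\le\frac12M(\rho')+A(\rho'-\rho)^{-K}$ for $a\le\rho<\rho'\le b$, then $M(a)\le C(K)A(b-a)^{-K}$ \cite{GG}.
\end{enumerate}

\subsection{Stable solutions of the extension problem}
\begin{definition}[Stable solution]
Let $O$ be relatively open in $\R^n\times[0,\infty)$ and let $U\in H^1_{loc}(O)\cap C(O)$. Let $f$ be $C^2$ on an open interval that contains the values of $u=U(\cdot,0)$. We call $U$ a stable solution in $O$ if, for all $\xi\in\V$ with compact support in $O$,
\[
\int\nabla U\cdot\nabla\xi\diff\mu=\int f(u)\xi\diff x
\quad\text{and}\quad
\Qc(\xi):=\|\nabla\xi\|^2-\int f'(u)\xi^2\diff x\ge0 .
\]
\end{definition}

The extension of a bounded stable solution for the integral or the spectral operator is a stable solution in $\Omega\times[0,\infty)$. The reason is that, in both cases, the extension minimizes $\|\nabla\cdot\|$ among functions with a given trace \cite{CS,CDDS,ST}.

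If $\chi$ is a cutoff function and $\varphi=\chi f(u)$, then (ii) applies to $U-P\varphi$ where $\chi=1$. Bootstrapping with the H\"older estimates for $I$ in \cite{Si} gives $u\in C^2_{loc}$. Hence, locally,
\begin{equation}\label{decomp}
U=P\varphi+h,\qquad\varphi\in C^2_c(\R^n),\qquad h\text{ as in (ii)}.
\end{equation}
We denote radial derivatives by
\[
\dot U=X\cdot\nabla U,\qquad\dot\varphi=x\cdot\nabla\varphi .
\]
Tangential derivatives commute with $P$, and scaling gives $X\cdot\nabla P\varphi=P(\dot\varphi+2s\varphi)$. Therefore $\nabla_xU$, $D_x^2U$ and $\dot U$ belong to $H^1_{loc}(O)$. Differentiating the kernel of $P$, we also see that
\begin{equation}\label{gradbd}
\nabla_xU\ \text{ and }\ y^\alpha\partial_yU\ \text{ are locally bounded in }O .
\end{equation}
These properties will only be used qualitatively.

\begin{remark}[Invariances]\label{R:dummy}\rm
Horizontal translations, dilations and multiplication by positive constants preserve stable solutions. They also preserve the signs of $f$, $f'$ and $f''$. If we regard $U$ as a function of additional tangential variables, it remains stable, as one sees by applying $\Qc\ge0$ on each slice. An interior estimate in dimension $n$ thus implies the same estimate in all lower dimensions.
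\end{remark}

\subsection{Separation of variables}
Let $\{Y_j\}$ be a real orthonormal basis of spherical harmonics on $S^{n-1}$, and let $\ell=\ell(j)$ be the degree of $Y_j$, with $\ell(0)=0$. The Mellin coefficients of a function $w$ on $\R^n$ are
\[
\mathcal M_j[w](\beta)=\int_0^\infty\!\!\int_{S^{n-1}}w(r\vartheta)\,Y_j(\vartheta)\,r^{\beta}\diff\vartheta\,\frac{\diff r}r .
\]
Define
\[
g(z)=\frac{\Gamma(z+s)}{\Gamma(z)},\qquad
\Lambda_\ell(\beta)=4^sg\Big(\frac{\ell+\beta}2\Big)\,g\Big(\frac{\ell+2m-\beta}2\Big).
\]
The formula for the Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives $I(|x|^{-\beta-2s}Y_j)=\Lambda_\ell(\beta)^{-1}|x|^{-\beta}Y_j$ for $0<\re\beta<2m$. By duality,
\begin{equation}\label{mellin}
\mathcal M_j[Iw](\beta)=\Lambda_\ell(\beta)^{-1}\mathcal M_j[w](\beta+2s),\qquad0<\re\beta<2m .
\end{equation}
Notice that $\Lambda_\ell(m+i\tau)>0$ for real $\tau$, and that \eqref{gamma} reads $g(1)g(m)>g(m/2)^2$.

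\section{Estimates for the symbol}\label{sec:symbol}
The argument of \S\ref{sec:monotone} leads to the quotients
\[
R_\ell(\tau)=\frac{\beta+2s}{\beta}\,\frac{\Lambda_\ell(\beta)}{\Lambda_\ell(m+i\tau)},\qquad\beta=-\eps+i\tau,
\]
where $\eps>0$ is small. We need a constant $c=c(n,s,\eps)>0$ such that
\begin{equation}\label{symb}
\log|R_\ell(\tau)|\ge\frac{c}{1+\tau^2}\qquad\forall\tau\in\R .
\end{equation}
Throughout this section $t=\tau/2$.

\subsection{The radial mode}
For $\sigma\in(0,1)$ let
\[
\omega_\sigma(v)=\frac{\sin\pi\sigma}{\cosh2\pi v+\cos\pi\sigma}.
\]
Its Fourier transform is $\sinh(\sigma w/2)/\sinh(w/2)$. Let $x>(1-\sigma)/2$ and $x'=x-(1-\sigma)/2$. Gauss's integral for the digamma function gives
\begin{equation}\label{poisson}
\begin{aligned}
\partial_x\log\Big|\frac{\Gamma(x+\sigma+it)}{\Gamma(x+it)}\Big|
&=\int_0^\infty e^{-x'w}\,\frac{\sinh(\sigma w/2)}{\sinh(w/2)}\cos(tw)\diff w\\
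&=\int_\R\omega_\sigma(v-t)\,\frac{x'}{x'^2+v^2}\diff v .
\end{aligned}
\end{equation}
We now show that, for $\ell=0$, it suffices to check the frequency $\tau=0$. The proof is a sign change argument of the kind used in the theory of total positivity \cite{Ka}.

\begin{lemma}[Radial mode]\label{L:radial}
If $n\ge5$ and \eqref{gamma} holds, then \eqref{symb} holds for $\ell=0$ and all sufficiently small $\eps$.
\end{lemma}
\begin{proof}
Set $p=1-\eps/2$, $q=m+\eps/2$ and $a=m/2>3/4$. Since $g(z+1)=(z+s)g(z)/z$,
\[
F(t):=\log|R_0|=\log\frac{|g(p+it)|\,|g(q+it)|}{|g(a+it)|^2}.
\]
By \eqref{gamma}, $F(0)>0$ for small $\eps$. Let $\sigma=s/2$ and $\omega=\omega_\sigma$. We factor
\[
g(z)=\frac{\Gamma(z+\sigma)}{\Gamma(z)}\,\frac{\Gamma(z+2\sigma)}{\Gamma(z+\sigma)} .
\]
For $x\in\{p,q,a\}$ put $x_1=x-(1-\sigma)/2>0$ and $x_2=x_1+\sigma$. Integrating \eqref{poisson} in $x$ we obtain $F=\omega*F_0$, where
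\[
F_0(v)=\sum_{k=1}^2\Big(\int_{a_k}^{q_k}-\int_{p_k}^{a_k}\Big)\frac{b\diff b}{b^2+v^2}
=:\int_0^\infty N(b)\,\frac{b\diff b}{b^2+v^2}.
\]
The step function $N$ is nonpositive on $(0,a_1)$. It is nonnegative on $(a_1,\infty)$, because $q_1\ge a_2$. For $v\ge0$, the quotient $(a_1^2+v^2)/(b^2+v^2)$ decreases in $v$ if $b<a_1$ and increases if $b>a_1$. Hence $(a_1^2+v^2)F_0(v)$ is nondecreasing on $[0,\infty)$. Its limit is $\frac12\sum_k(p_k^2+q_k^2-2a_k^2)$, which is positive since $p_k+q_k=2a_k+1$. Consequently there is $v_0\ge0$ such that $F_0\le0$ on $(0,v_0)$ and $F_0\ge0$ on $(v_0,\infty)$.

Write $V=\cosh2\pi v$, $T=\cosh2\pi t$ and $\gamma=\cos\pi\sigma\in(0,1)$. Then
\[
k_t(v):=\frac{\omega(v-t)+\omega(v+t)}{2\,\omega(v)}=\frac{(TV+\gamma)(V+\gamma)}{V^2+2\gamma TV+T^2+\gamma^2-1}.
\]
The derivative of this quotient with respect to $V$ has the numerator
\[
(T-1)\big[\gamma(2T+1)V^2+2(T^2+T+\gamma^2)V+\gamma\big((T+1)^2-\gamma^2\big)\big]\ge0 .
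\]
Thus $k_t$ is nondecreasing on $[0,\infty)$, and
\[
F(t)=2\int_0^\infty k_t\,\omega F_0\diff v\ge2k_t(v_0)\int_0^\infty\omega F_0\diff v=k_t(v_0)F(0)>0 .
\]
Finally, $v^2F_0(v)$ has a positive limit at infinity and $\omega$ decays exponentially. Therefore $t^2F(t)$ has a positive limit as well, and \eqref{symb} follows.
\end{proof}

\subsection{The nonradial modes}
\begin{lemma}[All modes]\label{L:all}
If $s\ge2/5$ and $5\le n<n_s$, then for all sufficiently small $\eps$ estimate \eqref{symb} holds uniformly in $\ell\ge0$.
\end{lemma}
\begin{proof}
Let $\kappa_0^2=(6s-1)/5$. Then $s\le\kappa_0\le\sqrt s$ and $3/2<m<4\kappa_0$. We divide the proof into four steps.

\noindent\boxed{1} \emph{The mode $\ell=0$.} By Lemma~\ref{L:radial}, it suffices to verify \eqref{gamma}. Let $p',q',a'$ be the numbers $1,m,m/2$ diminished by $(1-s)/2$. Formula \eqref{poisson} with $\sigma=s$ yields
\[
\log\frac{g(1)g(m)}{g(m/2)^2}=\frac12\int_\R\omega_s(v)\log\frac{(p'^2+v^2)(q'^2+v^2)}{(a'^2+v^2)^2}\diff v .
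\]
This is positive if $p'q'>a'^2$, that is, if $(m-2)^2<2+2s$. The latter holds because $-\frac12<m-2<4\sqrt s-2\le2\sqrt s\le\sqrt{2+2s}$.

\noindent\boxed{2} \emph{An integral representation for $\ell\ge1$.} Set
\[
b=\frac{\ell+m}2,\qquad d=\frac{m+\eps}2,\qquad\kappa=\frac d2,
\]
and take $\eps\le s/20$ so small that $\kappa\le\kappa_0$. Then
\begin{equation}\label{Rl}
|R_\ell|^2=\Big(1+\frac{s(s-\eps)}{t^2+\eps^2/4}\Big)e^{-\Theta},\qquad
e^{\Theta}=\frac{|g(b+it)|^4}{|g(b-d+it)|^2\,|g(b+d+it)|^2}.
\end{equation}
By continuity we may assume $t\ne0$. Euler's product for $\Gamma$ shows that
\[
\Theta=\int_E\frac{v'(B)}{v(B)}\diff B,\qquad
v(B)=\frac{((B-d)^2+t^2)((B+d)^2+t^2)}{(B^2+t^2)^2},
\]
where $E=\bigcup_{k\ge0}(b+k,b+k+s)$. With $\rho^2=\kappa^2+t^2$ and $Y=4\rho^2/(B^2+t^2)$, we have
\[
v=\frac{t^2+\kappa^2(1-Y)^2}{\rho^2},\qquad v'=\frac{4\kappa^2}{\rho^2}\,\frac{B\,Y(1-Y)}{B^2+t^2}.
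\]
Hence $v$ decreases up to $B_*=(4\rho^2-t^2)^{1/2}$, and then increases from $v_*=t^2/\rho^2$ to $1$. For $B\ge b$ we have $v(B)\ge(1-d/B)^2\ge1/81$, because $b-d\ge1/4$ and $d\le2$. This gives a first bound,
\begin{equation}\label{81}
e^\Theta\le81 .
\end{equation}

\noindent\boxed{3} \emph{Use of the density of $E$.} On $(B_*,\infty)$ we have
\[
0\le v'\le\frac{2\kappa^2}{\rho^3}\,Y^{3/2}(1-Y)\le\frac{3\kappa^2}{8\rho^3}.
\]
On this interval $v'$ first increases and then decreases. Indeed, $v'$ is a multiple of $\sqrt z\,(z-B_*^2)(z+t^2)^{-3}$ with $z=B^2$. Its logarithmic derivative in $z$, multiplied by $z+t^2$, is the decreasing function
\[
\frac{z+t^2}{2z}+\frac{z+t^2}{z-B_*^2}-3 .
\]
Every interval $J$ satisfies $|E\cap J|\le s|J|+s(1-s)$. We apply this to the superlevel sets of $v'$ in $(B_*,B)$, which are intervals. With $D=3s\kappa^2/(8\rho^3)$, the function $M(B)=\int_{E\cap(B_*,B)}v'$ therefore satisfies $M\le s(v-v_*)+(1-s)D$. Since also $M\le v-v_*$,
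\[
M\le s(v-v_*)+(1-s)\min\{v-v_*,D\}.
\]
Integrating by parts, we deduce
\[
\Theta\le\int_{B_*}^\infty\frac{\diff M}v=M(\infty)+\int_{B_*}^\infty\frac{Mv'}{v^2}\diff B
\le s\log\frac1{v_*}+(1-s)\log\Big(1+\frac D{v_*}\Big).
\]
Equivalently,
\[
t^2e^\Theta\le(\rho^2)^s\Big(t^2+\frac{3s\kappa^2}{8\rho}\Big)^{1-s}.
\]
The right hand side increases with $\kappa$, so we may replace $\kappa$ by $\kappa_0$ there, also in the definition of $\rho$. It then equals $\rho^2(1-w)^{1-s}$, where
\[
w=\frac{\kappa_0^2}{\rho^2}\Big(1-\frac{3s}{8\rho}\Big)\ge\frac{5\kappa_0^2}{8\rho^2}
\]
because $\rho\ge\kappa_0\ge s$. Taylor's formula gives $(1-w)^{1-s}\le1-(1-s)w-\frac12s(1-s)w^2$. Writing $r=\kappa_0^2/\rho$, we arrive at
\[
t^2e^\Theta\le t^2+s\kappa_0^2+s(1-s)\Big(\frac38r-\frac{25}{128}r^2\Big)\le t^2+s\kappa_0^2+\frac9{50}s(1-s).
\]
Since $\kappa_0^2=s-(1-s)/5$, this is
\begin{equation}\label{Theta}
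e^\Theta\le1+\frac{s_1^2}{t^2},\qquad s_1^2=s^2-\frac{s(1-s)}{50}.
\end{equation}

\noindent\boxed{4} \emph{Conclusion.} If $|t|\le s/20$, the first factor in \eqref{Rl} exceeds $300$, and \eqref{81} gives $|R_\ell|^2\ge3$. Now fix $s_2\in(s_1,s)$. If $\eps$ is small, the same factor is at least $1+s_2^2/t^2$ for all $|t|\ge s/20$. Combining this with \eqref{Theta} yields \eqref{symb}.
\end{proof}

\section{Nondecreasing nonlinearities}\label{sec:monotone}
In this section we assume one of the following alternatives:
\begin{enumerate}
\item[(G)] $s\ge2/5$ and $5\le n<n_s$;
\item[(R)] $n\ge5$, condition \eqref{gamma} holds, and all solutions and data are radial.
\end{enumerate}
We fix $\eps=\eps(n,s)\in(0,s)$ small enough for \S\ref{sec:symbol} and for Lemma~\ref{L:energy} below, and we set
\[
\eta_0=|X|^{-m-\eps}.
\]
By \eqref{gradbd}, $\eta_0\nabla U$ is square integrable near the origin.

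\subsection{A first order form of stability}
We call $\eta$ an \emph{admissible weight} if it is spherical, smooth for $X\ne0$, and satisfies $|D^k\eta|\le C\eta_0|X|^{-k}$ for $k=0,1,2$. For such $\eta$ and $\psi\in\V$ we define
\begin{align*}
\mathsf q(Z,\eta)&=\int\Big(\dot Z^2|\nabla\eta|^2+4s\,\dot Z\eta\,\nabla Z\cdot\nabla\eta-2s\,|\nabla Z|^2\eta\,(m\eta+\dot\eta)\Big)\diff\mu,\\
\mathsf b(Z,\eta,\psi)&=\int\Big(2s\,\nabla Z\cdot\nabla(\eta\psi)+\dot Z\,(2\nabla\eta\cdot\nabla\psi+\psi\Lc\eta)\Big)\diff\mu,\\
\mathsf J(Z,\eta,\psi)&=\mathsf q(Z,\eta)+2\,\mathsf b(Z,\eta,\psi)+\|\nabla\psi\|^2 .
\end{align*}
The integrands of $\mathsf q$ and $\mathsf b$ are bounded, respectively, by multiples of
\begin{equation}\label{integrands}
\eta_0^2|\nabla Z|^2\qquad\text{and}\qquad\eta_0|\nabla Z|\,\big(|\nabla\psi|+|\psi|/|X|\big).
\end{equation}

\begin{lemma}[Identity with a corrector]\label{L:identity}
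Let $\eta$ be admissible and $\psi\in\V$. Assume either that $Z=P\varphi$ with $\varphi\in C_c^2(\R^n)$, or that $Z=U$ is a stable solution in $B_1^+$, $\varphi=f(u)$, and $\eta,\psi$ have compact support in $B_1^+$. Then $\eta\dot Z\in\V$ and
\begin{equation}\label{identity}
\mathsf J(Z,\eta,\psi)=\|\nabla(\eta\dot Z+\psi)\|^2-\int\eta\dot\varphi\,(\eta\dot Z+2\psi)\diff x .
\end{equation}
In the second case, if $f'\ge0$, then $\mathsf J(U,\eta,\psi)\ge0$.
\end{lemma}
\begin{proof}
Suppose first that $\eta$ vanishes near $0$ and $\infty$. By \eqref{decomp}, $\dot Z$ solves the extension problem with datum $\dot\varphi+2s\varphi$. Hence, for $\xi=\eta^2\dot Z+2\eta\psi$,
\[
\int\nabla\dot Z\cdot\nabla\xi\diff\mu=\int\dot\varphi\,\xi\diff x+2s\int\nabla Z\cdot\nabla\xi\diff\mu .
\]
We insert this into the integral of the pointwise identity
\[
|\nabla(\eta\dot Z+\psi)|^2=\nabla\dot Z\cdot\nabla\xi+\dot Z^2|\nabla\eta|^2+2\dot Z\nabla\eta\cdot\nabla\psi-2\psi\nabla\dot Z\cdot\nabla\eta+|\nabla\psi|^2 .
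\]
Two terms still contain $\nabla\dot Z$, and we integrate them by parts. Since $\eta$ is spherical,
\[
-\int\psi\nabla\dot Z\cdot\nabla\eta\diff\mu=\int\dot Z\,(\nabla\psi\cdot\nabla\eta+\psi\Lc\eta)\diff\mu .
\]
Since $\nabla Z\cdot\nabla\dot Z=|\nabla Z|^2+\frac12X\cdot\nabla|\nabla Z|^2$ and $\operatorname{div}(y^\alpha X)=(2m+2)y^\alpha$,
\[
\int\eta^2\,\nabla Z\cdot\nabla\dot Z\diff\mu=-\int|\nabla Z|^2\eta\,(m\eta+\dot\eta)\diff\mu .
\]
Here the boundary term at height $y$ is $O(y^{2-2s}+y^{2s})$ by \eqref{gradbd}, so it disappears in the limit. This proves \eqref{identity}.

A general $\eta$ is approximated by truncations $\eta_k$ at the scales $1/k$ and $k$. All terms of $\mathsf J$ converge by \eqref{integrands} and \eqref{hardy}. Identity \eqref{identity} with the weight $\eta_k-\eta_{k'}$ and $\psi=0$ shows that $\eta_k\dot Z$ is a Cauchy sequence in $\V$. We may thus pass to the limit.

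Finally, if $\varphi=f(u)$, then $\dot\varphi=f'(u)\dot U$ on $\{y=0\}$. In this case \eqref{identity} becomes
\[
\mathsf J(U,\eta,\psi)=\Qc(\eta\dot U+\psi)+\int f'(u)\psi^2\diff x,
\]
which is nonnegative when $f'\ge0$.
\end{proof}

\subsection{The problem on the half-space}
We now show that, for the weight $\eta_0$, the best corrector makes $\mathsf J$ negative definite. We first need a bound for the weighted energy.

\begin{lemma}[Weighted energy]\label{L:energy}
If $\eps$ is small enough, $\varphi\in C_c^2(\R^n)$ and $Z=P\varphi$, then $\|\eta_0\nabla Z\|\lesssim\|\eta_0\varphi\|_*$.
\end{lemma}
\begin{proof}
Let $\bar Z(r)$ be the mean of $Z$ over the half-sphere of radius $r$ with weight $y^\alpha$, and let $W=Z-\bar Z$. By (i), $\|\eta_0W/|X|\|\lesssim\|\eta_0\nabla W\|$, with a constant independent of $\eps$. We test the equation for $Z$ with $\eta_0^2W$, truncating the weight as above. Since $W$ and $\partial_rW$ have mean zero on half-spheres,
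\[
\|\eta_0\nabla W\|^2-\frac12\int W^2\Lc(\eta_0^2)\diff\mu=\int\eta_0^2\varphi W\diff x\le\|\eta_0\varphi\|_*\|\nabla(\eta_0W)\| .
\]
We have $\Lc(\eta_0^2)=4\eps(m+\eps)\eta_0^2/|X|^2$, so the second term can be absorbed for small $\eps$. Hence $\|\eta_0\nabla W\|\lesssim\|\eta_0\varphi\|_*$.

By \eqref{mellin} and Plancherel's theorem, with $\beta=-\eps+i\tau$,
\begin{equation}\label{planch}
\|\eta_0\varphi\|_*^2=\frac1{2\pi}\sum_j\int_\R\frac{|\mathcal M_j[\varphi](\beta+2s)|^2}{\Lambda_\ell(m+i\tau)}\diff\tau .
\end{equation}
The divergence theorem gives $r^{2m+1}\bar Z'(r)=-C\int_{B_r}\varphi$. Therefore
\[
\|\eta_0\nabla\bar Z\|^2=C\int_0^\infty\Big(r^{-2m-\eps}\int_{B_r}\varphi\Big)^2\frac{\diff r}r
=C\int_\R\frac{|\mathcal M_0[\varphi](\beta+2s)|^2}{|2m-\beta|^2}\diff\tau .
\]
This is controlled by \eqref{planch}, because $\Lambda_0(m+i\tau)\lesssim1+\tau^2$.
\end{proof}

\begin{proposition}[Optimal corrector]\label{P:corrector}
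There is $c_0=c_0(n,s)>0$ with the following property. For $\varphi\in C_c^2(\R^n)$ and $Z=P\varphi$ there exists $\psi\in\V$ such that
\[
\mathsf J(Z,\eta_0,\psi)\le-c_0\|\eta_0\varphi\|_*^2,\qquad\|\nabla\psi\|\lesssim\|\eta_0\varphi\|_* .
\]
\end{proposition}
\begin{proof}
By \eqref{identity}, the minimizer of $\mathsf J(Z,\eta_0,\cdot)$ over $\V$ is $\psi=P(\eta_0\dot\varphi)-\eta_0\dot Z$, and
\begin{equation}\label{minJ}
-\mathsf J(Z,\eta_0,\psi)=\|\eta_0\dot\varphi\|_*^2-\int\eta_0^2\,\dot\varphi\,\dot Z\diff x .
\end{equation}
Minimality implies $\|\nabla\psi\|^2=-\mathsf b(Z,\eta_0,\psi)$. The bound on $\psi$ then follows from \eqref{integrands}, \eqref{hardy} and Lemma~\ref{L:energy}.

Integration by parts in $r$ and \eqref{mellin} give
\begin{align*}
\mathcal M_j[\dot\varphi](\beta+2s)&=-(\beta+2s)\,\mathcal M_j[\varphi](\beta+2s),\\
\mathcal M_j[\dot Z(\cdot,0)](\beta)&=-\beta\,\Lambda_\ell(\beta)^{-1}\mathcal M_j[\varphi](\beta+2s)
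\end{align*}
for $0<\re\beta<2m$. Since $\dot Z(x,0)=O(|x|)$ at the origin, both identities extend analytically to $\beta=-\eps+i\tau$. By Plancherel's theorem, \eqref{minJ} equals
\[
\frac1{2\pi}\sum_j\int_\R|\beta+2s|^2\Big(1-\re\frac1{R_\ell(\tau)}\Big)\frac{|\mathcal M_j[\varphi](\beta+2s)|^2}{\Lambda_\ell(m+i\tau)}\diff\tau .
\]
In case (R) only $\ell=0$ occurs. Thus, by Lemmas~\ref{L:radial} and~\ref{L:all}, estimate \eqref{symb} holds for every mode present. The product of the first two factors is then bounded below by a positive constant, and \eqref{planch} concludes the proof.
\end{proof}

\begin{remark}[Role of the corrector]\rm
If the trace of the test function $\eta_0\dot U$ is left unchanged, the same computation requires $\re R_\ell>1$. The corrector relaxes this to $\re(1/R_\ell)<1$. This amounts to using stability in its Birman--Schwinger form, which is available because $f'\ge0$.
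\end{remark}

\subsection{Truncation}
Next we transfer Proposition~\ref{P:corrector} to a half-ball. Here it is essential that $\mathsf J$ is local and of first order. Let $0\le\chi\le1$ be a spherical cutoff with compact support in $B_1^+$ and $\chi=1$ on $B_{3/4}^+$.

\begin{proposition}[Morrey estimate]\label{P:morrey}
Let $U$ be a stable solution in $B_1^+$ with $f,f'\ge0$ and $\Ec:=\|\nabla U\|_{L^2(B_1^+)}<\infty$. Then $\varphi=\chi f(u)$ satisfies
\begin{equation}\label{morrey}
\int_{B_r}\varphi\diff x\lesssim r^{2m+\eps}\Ec\qquad\forall r>0 .
\end{equation}
\end{proposition}
\begin{proof}
Let $Z=P\varphi$ and $h=U-Z$. We have $\|\nabla Z\|^2=\int\nabla U\cdot\nabla(\chi Z)\diff\mu$. Hence \eqref{hardy} and (ii) yield
\begin{equation}\label{Zh}
\|\nabla Z\|+\sup_{B_{1/2}^+}|\nabla h|\lesssim\Ec .
\end{equation}
Let $K=\|\eta_0\varphi\|_*<\infty$, and let $\psi$ be given by Proposition~\ref{P:corrector}. For $\delta\in(0,1)$ choose a spherical logarithmic cutoff $0\le\zeta\le1$, supported in $B_{1/2}^+$, with $|\nabla\zeta|\le\delta/|X|$ and $\zeta=1$ on $B_\rho^+$ for some $\rho=\rho(\delta)>0$.

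We compare $\mathsf J(U,\zeta\eta_0,\zeta\psi)$ with $\mathsf J(Z,\eta_0,\psi)$. By \eqref{hardy},
\[
\|\nabla(\zeta\psi)\|^2\le(1+\delta/m)^2\|\nabla\psi\|^2\le\|\nabla\psi\|^2+C\delta K^2 .
\]
In $B_\rho^+$ the integrands of $\mathsf q$ and $\mathsf b$ differ by at most
\[
C\eta_0|\nabla h|\,\big(\eta_0|\nabla h|+\eta_0|\nabla Z|+|\nabla\psi|+|\psi|/|X|\big).
\]
Since $\eta_0\in L^2(B_1^+)$, \eqref{Zh} and Lemma~\ref{L:energy} bound the integral of this expression by $C(\Ec^2+\Ec K)$. Outside $B_\rho^+$ the weight $\eta_0$ is bounded. There, by \eqref{integrands} and \eqref{Zh}, the contributions of $\mathsf q$ and $\mathsf b$ to either functional are at most $C_\delta(\Ec^2+\Ec K)$ in absolute value. Lemma~\ref{L:identity} now gives
\[
0\le\mathsf J(U,\zeta\eta_0,\zeta\psi)\le-c_0K^2+C\delta K^2+C_\delta(\Ec^2+\Ec K).
\]
Choosing $\delta$ small, we obtain $K\lesssim\Ec$. Finally, $\varphi\ge0$ and the kernel of $I$ is $c_{n,s}|x-z|^{-2m}$. Therefore $r^{-4m-2\eps}(\int_{B_r}\varphi)^2\lesssim K^2$, which gives \eqref{morrey}.
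\end{proof}

\subsection{Pointwise estimates}
Let $U$ be a solution in $B_2^+$ with $f\ge0$. Let $\zeta\ge0$ be a spherical cutoff supported in $B_2^+$ and equal to $1$ on $B_1^+$. Testing with $\zeta$ and with $\zeta U$ gives
\begin{gather*}
\int\zeta f(u)\diff x=-\int U\Lc\zeta\diff\mu,\\
\int\zeta|\nabla U|^2\diff\mu=\int\zeta f(u)u\diff x+\frac12\int U^2\Lc\zeta\diff\mu .
\end{gather*}
Consequently,
\begin{equation}\label{interp}
\|\nabla U\|_{L^2(B_1^+)}^2\lesssim\|U\|_{L^\infty(B_2^+)}\|U\|_{L^1(B_2^+)} .
\end{equation}

\begin{corollary}[Radial solutions]\label{C:radial}
Let $n\ge5$ and assume \eqref{gamma}. If $U$ is a bounded radial stable solution in $B_2^+$ with $f,f'\ge0$, then
\[
|U(0)|^2\lesssim\|U\|_{L^\infty(B_2^+)}\|U\|_{L^1(B_2^+)} .
\]
\end{corollary}
\begin{proof}
We use the notation of Proposition~\ref{P:morrey}. Summing \eqref{morrey} over dyadic annuli gives $Z(0)=c_{n,s}\int|x|^{-2m}\varphi\diff x\lesssim\Ec$. By \eqref{Zh} and \eqref{hardy},
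\[
|h(0)|\lesssim\|h\|_{L^1(B_{1/2}^+)}+\Ec\lesssim\|U\|_{L^1(B_1^+)}+\Ec .
\]
It remains to apply \eqref{interp}.
\end{proof}

\begin{theorem}[H\"older estimate: nondecreasing nonlinearities]\label{T:monotone}
Let $s\in[2/5,1)$ and $1\le n<n_s$. There is $\eps=\eps(s)>0$ such that every stable solution $U$ in $B_1^+$ with $f,f'\ge0$ satisfies
\[
\|U\|_{C^\eps(B_{1/2}^+)}\lesssim\|U\|_{L^1(B_1^+)} .
\]
\end{theorem}
\begin{proof}
Since $n_s>5$, Remark~\ref{R:dummy} allows us to assume (G). Suppose first that $U$ is a bounded stable solution in $B_2^+$, and let $\nu=f(u)\mathbf 1_{B_{1/2}}$. We apply Proposition~\ref{P:morrey} to half-balls of radius $1/2$ centered at points of $B_{1/2}$. This gives $\int_{B_r(z)}\nu\lesssim r^{2m+\eps}\Ec$ for all $z\in\R^n$ and $r>0$, whence
\[
|\nabla P\nu(x,y)|\lesssim\int\frac{\nu(z)\diff z}{(|x-z|+y)^{2m+1}}\lesssim y^{\eps-1}\Ec .
\]
Thus the $C^\eps$ seminorm of $P\nu$ is at most $C\Ec$. Since $0\le\nu\le\chi f(u)$, \eqref{Zh} also gives $\|\nabla P\nu\|\lesssim\Ec$. Applying (ii) to $U-P\nu$, and then \eqref{interp}, we get
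\begin{equation}\label{holder0}
\|U\|_{C^\eps(B_{1/4}^+)}\lesssim\|U\|_{L^\infty(B_2^+)}^{1/2}\|U\|_{L^1(B_2^+)}^{1/2}.
\end{equation}

Now let $U$ be as in the statement and set $M(\rho)=\sup_{B_\rho^+}|U|$. Let $\frac34\le\rho<\rho'\le\frac78$. We apply \eqref{holder0} to half-balls of radius $(\rho'-\rho)/2$ centered at points of $B_\rho$, and (iii) at the remaining points of $B_\rho^+$. Young's inequality yields
\[
M(\rho)\le\tfrac12M(\rho')+C(\rho'-\rho)^{-2m-2}\|U\|_{L^1(B_1^+)}.
\]
By (iv), $M(3/4)\lesssim\|U\|_{L^1(B_1^+)}$. A further application of \eqref{holder0} and (iii) gives the assertion.
\end{proof}

\section{Convex nonlinearities}\label{sec:convex}
In this section $s<1/2$, so that $\alpha\in(0,1)$. The nonlinearity is convex, and no sign is imposed on $f$ or $f'$. We work with the tensor product boxes
\[
Q_r(z)=z+(-r,r)^n,\qquad D_r(z)=Q_r(z)\times(0,r),
\]
and omit $z$ when $z=0$. A stable solution \emph{on} $\bar D_r$ is one defined in a neighborhood of $\bar D_r$. We study the vector
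\[
H=(\partial_{11}U,\dots,\partial_{nn}U)
\]
of pure tangential second derivatives. Its components solve $\Lc H_i=0$ for $y>0$. They are locally square integrable up to $y=0$, which is in general false for $\partial_{yy}U$; compare \cite[\S2.5]{NOS}.

\subsection{Almost harmonicity}
Let $w_i=\max\{-H_i,0\}$. For a box $D$ we define the \emph{defect} $\delta(D)$ by
\[
\delta(D)^2=\sum_{i=1}^n\sup\Big\{\Big|\int\nabla w_i\cdot\nabla\psi\diff\mu\Big|^2:\ \psi\in C_c^\infty(D),\ \|\nabla\psi\|\le1\Big\}.
\]
These test functions vanish near $y=0$. By orthogonality, $\sum_k\delta(D^k)^2\le\delta(D)^2$ for disjoint boxes $D^k\subset D$.

For first derivatives, nonlocal stability is known to penalize changes of sign; see \cite{CSV,FS}. The next lemma is a local counterpart for second derivatives.

\begin{lemma}[Bound for the defect]\label{L:defect}
If $U$ is a stable solution on $\bar D_{2r}$, then $\delta(D_r)\lesssim r^{-1}\|H\|_{L^2(D_{2r})}$.
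\end{lemma}
\begin{proof}
The function $-H_i$ solves the extension problem with datum
\[
f'(u)(-H_i)-f''(u)(\partial_iu)^2\le f'(u)(-H_i).
\]
Let $\zeta$ be a cutoff supported in $\bar D_{2r}$ and equal to $1$ on $D_r$. Testing with $w_i\zeta^2$ gives $\Qc(w_i\zeta)\le\|w_i\nabla\zeta\|^2$. For $\psi\in C_c^\infty(D_r)$ and $t\in\R$, stability implies
\[
0\le\Qc(w_i\zeta+t\psi)=\Qc(w_i\zeta)+2t\int\nabla w_i\cdot\nabla\psi\diff\mu+t^2\|\nabla\psi\|^2 .
\]
Minimizing in $t$ concludes the proof.
\end{proof}

To exploit a small defect we need an inequality on horizontal slices.

\begin{lemma}[Almost separately convex functions]\label{L:slice}
Let $v\in C^2(\bar Q_3)$, and let $Q'\subset Q_{3/2}$ be a cube of side $\theta$ with edges parallel to the axes. Then
\[
\sum_i\int_{Q'}|\partial_{ii}v|\lesssim\theta^{n-1}\sum_i\int_{Q_3}|\partial_{ii}v|+e,\qquad
e:=\sum_i\min_\pm\int_{Q_3}(\partial_{ii}v)^\pm .
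\]
\end{lemma}
\begin{proof}
For $w\in C^2([-3,3])$ and either choice of sign,
\begin{equation}\label{1d}
\sup_{(-3/2,3/2)}|w|+\int_{-3/2}^{3/2}|w''|\lesssim\int_{-3}^3|w|+\int_{-3}^3(w'')^\pm .
\end{equation}
To see this, multiply $|w''|=2(w'')^\pm\mp w''$ by a cutoff, integrate by parts twice, and use the embedding $W^{2,1}\subset L^\infty$.

Write $Q'=J_1\times\dots\times J_n$. We apply \eqref{1d} in the variable $x_1$, and then its bound for the supremum successively in $x_2,\dots,x_n$:
\[
\int_{Q'}|\partial_{11}v|\lesssim\int_{(-3,3)\times J_2\times\dots\times J_n}|v|+e\lesssim\theta^{n-1}\int_{Q_3}|v|+e .
\]
The same holds in the other directions. We may subtract from $v$ any polynomial of degree at most one in each variable. Let $\Pi_i$ be the $L^2(-3,3)$ projection onto affine functions of $x_i$. These operators commute and are bounded on $L^1(Q_3)$. As in \cite{DS}, it follows that
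\[
\int_{Q_3}|v-\Pi_1\cdots\Pi_nv|\lesssim\sum_i\int_{Q_3}|v-\Pi_iv|\lesssim\sum_i\int_{Q_3}|\partial_{ii}v|,
\]
which finishes the proof.
\end{proof}

\begin{lemma}[Vanishing defect]\label{L:rigid}
Let $U^k$ be stable solutions on $\bar D_4$, with convex nonlinearities $f_k$. Assume that $\|H^k\|_{L^1(D_4)}=1$ and $\delta^k(D_4)\to0$. Then a subsequence of $H^k$ converges, locally uniformly in $D_4$, to a limit $H$ such that
\begin{equation}\label{rigid}
\|H\|^2_{L^2(Q_1\times(\theta/2,\theta))}<C_0\theta^\alpha,\qquad\|H\|_{L^1(D_\theta)}<C_0\theta^{2m+1}
\end{equation}
for all $\theta\in(0,1/2)$, where $C_0=C_0(n,s)$.
\end{lemma}
\begin{proof}
Convergence follows from (iii), and $\|H\|_{L^1(D_4)}\le1$. Since the defects tend to zero, $w_i=\max\{-H_i,0\}$ solves $\Lc w_i=0$ in $D_4$ in the sense of distributions. By the strong maximum principle, $w_i$ is either zero or positive throughout $D_4$. Hence no component $H_i$ changes sign.

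Take $0\le\zeta\in C_c^\infty(Q_4)$ with $\zeta=1$ on $Q_3$, and let $\phi(y)=\int H_i(x,y)\zeta(x)\diff x$. Then $(y^\alpha\phi')'=-y^\alpha\int H_i(x,y)\Delta\zeta(x)\diff x$. Thus $y^\alpha\phi'$ has total variation at most $C$ on $(0,4)$. By (iii), $|\phi(1)|+|\phi'(1)|\lesssim1$. It follows that $|\phi'|\lesssim y^{-\alpha}$, and so $|\phi|\lesssim1$. Since $H_i$ has a sign,
\[
\int_{Q_3}|H(x,y)|\diff x\lesssim1,\qquad0<y<4 .
\]
We apply Lemma~\ref{L:slice} to $U^k(\cdot,y)$ and let $k\to\infty$. The term $e$ tends to zero. Hence $\int_{Q'}|H(x,y)|\diff x\lesssim\theta^{n-1}$ for all cubes $Q'\subset Q_{3/2}$ of side $\theta$. Integration in $y$ gives the second bound in \eqref{rigid}, because $n+\alpha=2m+1$. Taking cubes of side $y$ and using (iii), we also get $|H(x,y)|\lesssim1/y$ on $Q_1\times(0,\frac12)$. Therefore $\int_{Q_1}|H(x,y)|^2\diff x\lesssim1/y$, which gives the first bound.
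\end{proof}

\subsection{Weighted estimates for second derivatives}
\begin{proposition}[Reverse H\"older and Caccioppoli inequalities]\label{P:reverse}
If $U$ is a stable solution on $\bar D_2$, then
\[
\|H\|_{L^2(D_1)}\lesssim\min\big\{\|H\|_{L^1(D_2)},\ \|U\|_{L^1(D_2)}\big\}.
\]
\end{proposition}
\begin{proof}
Let $G$ stand for either $H$ or $U$. There are three steps.

\noindent\boxed{1} \emph{One layer.} For each $\theta\in(0,1/2)$ there is $C_\theta$ such that every stable solution on $\bar D_4$ satisfies
\begin{equation}\label{layer}
\|H\|^2_{L^2(Q_1\times(\theta/2,\theta))}\le C_0\theta^\alpha\|H\|_{L^1(D_4)}^2+C_\theta\,\delta(D_4)^2 .
\end{equation}
Otherwise there are counterexamples $U^k$ with $C_\theta=k$ and $\|H^k\|_{L^1(D_4)}=1$. The left hand side is bounded by (iii), so $\delta^k(D_4)\to0$. This contradicts Lemma~\ref{L:rigid}.

\noindent\boxed{2} \emph{Summation over layers.} Since $\alpha>0$, the Cauchy--Schwarz inequality gives
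\[
\|H\|^2_{L^1(D_{4r}(z))}\lesssim r^{2m+2}\int_{D_{4r}(z)}\frac yr\,|H|^2\diff\mu .
\]
Rescaling \eqref{layer}, we therefore obtain
\[
\int_{Q_r(z)\times(\theta r/2,\theta r)}|H|^2\diff\mu\le C\theta^\alpha\int_{D_{4r}(z)}\frac yr\,|H|^2\diff\mu+C_\theta r^2\delta(D_{4r}(z))^2 .
\]
Let $r=2^{-k}\le1/4$ and tile $Q_1$ with cubes $Q_r(z)$. The boxes $D_{4r}(z)$ lie in $D_2$ and split into $4^n$ families of disjoint boxes. We sum over $z$, and then over all dyadic $r\le r_0$. Since $\sum_{r>y/4}y/r\le8$, Lemma~\ref{L:defect} yields
\[
\int_{Q_1\times(0,\theta r_0)}|H|^2\diff\mu\le C\big(\theta^\alpha+C_\theta r_0^2\big)\|H\|^2_{L^2(D_4)} .
\]
Given $\gamma>0$, we choose first $\theta$ and then $r_0$ so that this constant is at most $\gamma$. For $y>\theta r_0$ we use (iii). The result is
\begin{equation}\label{absorb}
\|H\|^2_{L^2(D_1)}\le\gamma\|H\|^2_{L^2(D_4)}+C_\gamma\|G\|^2_{L^1(D_4)} .
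\end{equation}

\noindent\boxed{3} \emph{Absorption.} Let $U$ be a stable solution on $\bar D_2$. Let $1\le\rho<\rho'\le2$ and $r=(\rho'-\rho)/8$. We cover $Q_\rho\times(0,r)$ by a grid of boxes $D_r(z)$ and apply the rescaled form of \eqref{absorb} to each of them. The boxes $D_{4r}(z)$ lie in $D_{\rho'}$ and have bounded overlap. In the rest of $D_\rho$ we use (iii). For small $\gamma$ and some $K=K(n,s)$, this gives
\[
\|H\|^2_{L^2(D_\rho)}\le\tfrac12\|H\|^2_{L^2(D_{\rho'})}+C(\rho'-\rho)^{-K}\|G\|^2_{L^1(D_2)} .
\]
The assertion follows from (iv).
\end{proof}

So far there has been no upper bound on the dimension. It enters only in the last step.

\begin{theorem}[H\"older estimate: convex nonlinearities]\label{T:convex}
Let $s\in(0,1/2)$ and $1\le n\le4$. Every stable solution $U$ in $B_1^+$ with convex $f$ satisfies
\[
\|U\|_{C^s(B_{1/2}^+)}\lesssim\|U\|_{L^1(B_1^+)} .
\]
\end{theorem}
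\begin{proof}
For each $\theta\in(0,1/2)$ there is $C_\theta$ such that every stable solution on $\bar D_4$ satisfies
\begin{equation}\label{decay}
\|H\|_{L^1(D_\theta)}\le C_0\theta^{2m+1}\|H\|_{L^1(D_4)}+C_\theta\,\delta(D_4).
\end{equation}
This is proved in the same way as \eqref{layer}. Indeed, by Proposition~\ref{P:reverse} the normalized counterexamples $H^k$ are bounded in $L^2(D_1)$. They therefore converge in $L^1(D_\theta)$, in contradiction with \eqref{rigid}.

Let $U$ be a stable solution on $\bar D_2$, and set $A=\|U\|_{L^1(D_2)}$. By Lemma~\ref{L:defect} and Proposition~\ref{P:reverse}, $\delta(D_{1/2})\lesssim A$. For $z\in Q_{1/4}$ and $r\le1/4$ let $M(r)=\|H\|_{L^1(D_r(z))}$. Rescaling \eqref{decay} gives
\[
M(\theta r/4)\le C_0\theta^{2m+1}M(r)+C\,C_\theta\,r^{m+2}A .
\]
The condition $n\le4$ is equivalent to $2m+s\le m+2$. We fix $\theta$ with $C_0\theta^{2m+1}\le\frac12(\theta/4)^{2m+s}$ and iterate, obtaining $M(r)\lesssim r^{2m+s}A$. By (iii),
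\[
|\Delta_xU|\lesssim|H|\lesssim y^{s-2}A\qquad\text{in }Q_{1/4}\times(0,\tfrac18).
\]
We now integrate $\partial_y(y^\alpha\partial_yU)=-y^\alpha\Delta_xU$ downward from $y=1/8$, which gives $|\partial_yU|\lesssim y^{s-1}A$. The function $w=y^\alpha\partial_yU$ solves $\operatorname{div}(y^{-\alpha}\nabla w)=0$. Hence (iii) yields $|\partial_y\nabla_xU|\lesssim y^{s-2}A$ in $D_{1/16}$. One more integration shows that $|\nabla U|\lesssim y^{s-1}A$ there. Therefore $\|U\|_{C^s(D_{1/16})}\lesssim A$, and the assertion follows by scaling and covering.
\end{proof}

\section{Extremal solutions}\label{sec:extremal}
Let $f$ satisfy \eqref{hypf}. We use the following results of \cite{RS}.
\begin{enumerate}
\item[(a)] There is $\lambda^*\in(0,\infty)$ such that \eqref{gelfand} has no bounded solution for $\lambda>\lambda^*$. For $\lambda<\lambda^*$ it has a minimal solution $u_\lambda$, which is bounded, positive, continuous and stable. As $\lambda\uparrow\lambda^*$, the functions $u_\lambda$ increase to a weak solution $u^*\in L^1(\Omega)$.
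\item[(b)] If $\Omega$ is convex, there are $\varrho,C>0$, independent of $\lambda$, such that $u_\lambda\le C\|u_\lambda\|_{L^1(\Omega)}$ within distance $\varrho$ of $\partial\Omega$.
\end{enumerate}
For the spectral operator in a ball we take $f$ smooth, as in \cite{CDDS}. That work establishes (a) with $u^*\phi_1\in L^1(\Omega)$, where $\phi_1$ is the first Dirichlet eigenfunction.

In both cases the extension $U_\lambda(\cdot,y)$ is an average of the corresponding heat semigroup applied to $u_\lambda$ \cite{ST}. Hence
\begin{equation}\label{unif}
0\le U_\lambda\le\|u_\lambda\|_{L^\infty(\Omega)},\qquad
\sup_{\lambda<\lambda^*}\|U_\lambda\|_{L^1(S)}<\infty
\end{equation}
for every compact set $S\subset\Omega\times[0,\infty)$.

\subsection{The ball}
Boundedness for $2\le n\le6$ is known \cite{CDDS,SP}. The next result thus completes the picture for all $n\ge2$.

\begin{theorem}[Critical dimension in the ball]\label{T:ball}
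Let $\Omega=B_1$, $n\ge5$ and $s\in(0,1)$.
\begin{enumerate}
\item If \eqref{gamma} holds, then $u^*$ is bounded for every $f$ satisfying \eqref{hypf}. The same is true for the spectral operator and smooth $f$.
\item If \eqref{gamma} fails, and in particular if $n\ge10$, there is a convex $f$ satisfying \eqref{hypf} for which the extremal solution of \eqref{gelfand} is unbounded.
\end{enumerate}
\end{theorem}
\begin{proof}
\noindent\boxed{1} \emph{Boundedness.} The class of nonnegative, radially nonincreasing functions is preserved by multiplication with $\mathbf 1_{B_1}$. It is also preserved by convolution with Gaussian or stable densities. By Trotter's formula, both solution operators preserve this class. Since $u_\lambda$ is the limit of the monotone iteration starting from $0$, it is radial and $\|u_\lambda\|_{L^\infty}=u_\lambda(0)$. Corollary~\ref{C:radial}, rescaled to $B_{1/2}^+$, and \eqref{unif} give $u_\lambda(0)^2\le Cu_\lambda(0)$ with $C$ independent of $\lambda$.

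\noindent\boxed{2} \emph{A singular solution.} Letting $\beta\downarrow0$ in $\Laps(|x|^{-\beta}-1)/\beta=\beta^{-1}\Lambda_0(\beta)|x|^{-\beta-2s}$, we find
\[
\Laps(-\log|x|)=A|x|^{-2s},\qquad2sA=4^sg(1)g(m).
\]
Let $u$ be $-\log|x|$ minus the $s$-harmonic function in $B_1$ with the same exterior values. The Poisson kernel of $B_1$ has unit mass and is proportional to $(1-|x|^2)^s(|z|^2-1)^{-s}|x-z|^{-n}$ \cite{La}. The mean of $|x-z|^{-n}$ over $|z|=R$ is $R^{2-n}/(R^2-|x|^2)$. With $\rho=|x|^2$, the substitution $R^2=1+(1-\rho)\sigma$ leads to
\[
u=\frac{\sin\pi s}{2\pi}\int_0^\infty\log\Big(\frac{1+(1-\rho)\sigma}\rho\Big)\frac{\diff\sigma}{\sigma^s(1+\sigma)} .
\]
Differentiating,
\[
-\partial_\rho u=\frac{\sin\pi s}{2\pi\rho}\int_0^\infty\frac{\sigma^{-s}\diff\sigma}{1+(1-\rho)\sigma}=\frac{(1-\rho)^{s-1}}{2\rho}.
\]
Thus, in $B_1$,
\[
u(x)=\int_{|x|}^1(1-r^2)^{s-1}\frac{\diff r}r,\qquad\Laps u=A|x|^{-2s}.
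\]
Near the origin $u$ is of class $H^1$. Near $\partial B_1$ it is a smooth multiple of $(1-|x|^2)_+^s$. Hence $u\in H^s(\R^n)$.

Define $f$ on $[0,\infty)$ by $f(u(x))=A|x|^{-2s}$. Then $f(0)=A$ and
\[
f'(u(x))=4^sg(1)g(m)\,|x|^{-2s}(1-|x|^2)^{1-s}.
\]
So $f'$ increases from $0$ to $\infty$. Therefore $f$ is convex and satisfies \eqref{hypf}, and $u$ solves \eqref{gelfand} with $\lambda=1$. If \eqref{gamma} fails, the sharp Hardy inequality \cite{He} gives
\begin{equation}\label{strict}
\int f'(u)\xi^2\diff x<4^sg(m/2)^2\int\frac{\xi^2}{|x|^{2s}}\diff x\le\|(-\Delta)^{s/2}\xi\|_{L^2(\R^n)}^2
\end{equation}
for every nonzero $\xi\in H^s(\R^n)$ that vanishes outside $B_1$.

\noindent\boxed{3} \emph{Unboundedness of $u^*$.} We argue in the spirit of \cite{BV}. Monotone iteration shows that $u_\lambda\le u$ whenever $\lambda\le1$ and $\lambda<\lambda^*$. If $\lambda^*>1$, then $\xi=u-u_1\ge0$ is nonzero, and by convexity
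\[
\|(-\Delta)^{s/2}\xi\|^2_{L^2(\R^n)}=\int\big(f(u)-f(u_1)\big)\xi\diff x\le\int f'(u)\xi^2\diff x .
\]
This contradicts \eqref{strict}. Hence $\lambda^*\le1$ and $u^*\le u$.

Suppose that $u^*$ is bounded. Let $S$ be the solution operator of the linear Dirichlet problem, which is compact on $C_0(B_1)$. Since $\lambda^*f'(u^*)\le f'(u)$, inequality \eqref{strict} shows that $\xi\mapsto\xi-\lambda^*S(f'(u^*)\xi)$ is injective, and hence invertible. Extend $f$ by $A$ to negative arguments; the extension is $C^1$ because $f'(0)=0$. The implicit function theorem now produces bounded solutions for some $\lambda>\lambda^*$, which contradicts (a).

\noindent\boxed{4} \emph{The case $n\ge10$.} Here $m>4$. Since $\log g$ is concave, $g(m)/g(m/2)^2$ decreases with $m$. Moreover,
\[
\frac{g(1)g(4)}{g(2)^2}=\frac{(2+s)(3+s)}{6(1+s)}\le1,
\]
so \eqref{gamma} fails.
\end{proof}

\subsection{General domains}
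\begin{theorem}[Regularity of extremal solutions]\label{T:domains}
Let $\Omega$ be a bounded smooth domain and let $f$ satisfy \eqref{hypf}. Assume one of the following:
\begin{enumerate}
\item $s\in[2/5,1)$ and $n<n_s$;
\item $s\in(0,1)$, $n\le4$ and $f$ is convex.
\end{enumerate}
Then the extremal solution of \eqref{gelfand} is locally H\"older continuous in $\Omega$. If $\Omega$ is convex, then $u^*\in L^\infty(\Omega)$. In particular, for $s\in[0.86,1)$, the extremal solution is bounded for all smooth convex $\Omega\subset\R^n$ and all $f$ satisfying \eqref{hypf} if and only if $n\le9$.
\end{theorem}
\begin{proof}
If $s\ge1/2$, the second alternative is contained in the first. Thus Theorem~\ref{T:monotone} or Theorem~\ref{T:convex} applies to $U_\lambda$ on small half-balls centered in $\Omega$. Together with \eqref{unif}, it bounds a H\"older norm of $u_\lambda$ on compact subsets of $\Omega$, uniformly in $\lambda$. If $\Omega$ is convex, (b) provides a uniform bound near $\partial\Omega$. We then let $\lambda\uparrow\lambda^*$. The last assertion follows from Theorem~\ref{T:ball} and the fact that $n_s>9$ for $s\ge0.86$.
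\end{proof}

\begin{remark}[Remaining cases]\label{R:open}\rm
The function $n_s$ comes from the elementary estimates in Lemma~\ref{L:all}, and we do not claim that it is sharp. Without radial symmetry, we leave open the pairs $(n,s)$ that satisfy \eqref{gamma} but are not covered by Theorem~\ref{T:domains}. For convex $f$, all of them have $5\le n\le9$ and $s<0.86$. We also do not address boundedness near the boundary of a nonconvex domain.
\end{remark}

\end{document}
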